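\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}[section]
\newtheorem{cor}[lm]{Corollary}
\newtheorem{prop}[lm]{Proposition}
\newtheorem{conj}{Conjecture}

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Distances in Convex Polygons: Energy and Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the multiplicities $m_d$ of the distances between the vertices of a convex $N$-gon. We show that for large $N$ the regular polygon uniquely maximizes $\sum m_d^2$, confirming a conjecture of Erd\H{o}s and Fishburn, and that $\sum m_d^2\le CN^{29/10}$ when no circle contains more than $\sqrt N$ vertices.
\end{abstract}

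\maketitle

\section{Introduction}

Let $P\subset\bbr^2$ be a set of $N$ points in convex position, that is, the vertex set of a strictly convex polygon. For $d>0$, let $m_d$ be the number of unordered pairs of points of $P$ at distance $d$. The number of distinct distances and the distance energy are
\[
D(P):=\#\{d:m_d>0\},\qquad E(P):=\sum_{d>0}m_d^2.
\]
The regular $N$-gon $R_N$ has $D(R_N)=\lfloor N/2\rfloor$ and
\begin{equation}\label{reg}
E(R_N)=\begin{cases}N^2(N-1)/2,&N\text{ odd},\\ N^2(N-1)/2-N^2/4,&N\text{ even}.\end{cases}
\end{equation}
Altman \cite{A63} proved that $D(P)\ge\lfloor N/2\rfloor$, as conjectured by Erd\H{o}s \cite{E46}, and that for odd $N$ only $R_N$ gives equality. Fishburn \cite{F95} showed that for even $N\ge8$ the extremal sets are again subsets of regular polygons.

For the energy, Lefmann and Thiele \cite{LT95} proved $E(P)\les N^3$ by counting isosceles triangles. This is the correct order of magnitude. The extremal problem is the subject of the following conjecture from \cite{EF95}; see also \cite[Problem 94]{Bl}.

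\begin{conj}[Erd\H{o}s--Fishburn]\label{conj}
For all sufficiently large $N$, every set $P$ of $N$ points in convex position satisfies $E(P)\le E(R_N)$.
\end{conj}

Our first result settles the conjecture and the case of equality.

\begin{thm}\label{tEF}
There is an absolute constant $N_0$ such that every set $P$ of $N\ge N_0$ points in convex position satisfies $E(P)\le E(R_N)$, with equality only if $P$ is a regular polygon.
\end{thm}

Some restriction on $N$ is necessary; see Section~\ref{sex}. We do not compute $N_0$, and we do not determine the small exceptions.

The proof rests on a power saving over the Lefmann--Thiele bound. Let $w(P)$ be the largest number of points of $P$ on one circle.

\begin{thm}\label{tE}
Every set $P$ of $N$ points in convex position satisfies
\[
E(P)\les N^{29/10}+w(P)^{1/5}N^{14/5}.
\]
In particular, $D(P)\ges N^{11/10}$ if $w(P)\le\sqrt N$.
\end{thm}

Erd\H{o}s asked whether sets with no three collinear and no four concyclic points determine superlinearly many distances; see \cite[Chapter 5]{BMP}. Theorem~\ref{tE} answers this for sets in convex position. Superlinear bounds were known for points on algebraic curves of bounded degree containing no line or circle, by Charalambides \cite{C14} and Pach--de Zeeuw \cite{PZ17}. Recently, Pham and Shen \cite{PS26} obtained a subcubic energy estimate for certain sets in thin annuli. Their proof, like ours, treats rich isometries and conics separately. For angles in place of distances, see Konyagin, Passant and Rudnev \cite{KPR} and Bhowmick, Roche-Newton and Warren \cite{BRW}.

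We can also describe the polygons with few distances. Let $J(P)$ be the least number of concentric circles which, together with their center, cover $P$.

\begin{thm}\label{tD}
For every $\ep>0$, the following hold for all sets $P$ of $N\ge N_0(\ep)$ points in convex position.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $D(P)\ge\min\bigl\{(1-\ep)\frac{J(P)+1}{4}N,\ N^{101/100}\bigr\}$.
\item If $D(P)\le(\frac34-\ep)N$, then $P$ is a subset of a regular polygon.
\end{enumerate}
\end{thm}

The linear dependence on $J(P)$ and the constant $3/4$ are best possible. Thus (ii) determines asymptotically how far the classification of Altman and Fishburn extends.

The main idea comes from Fang, He and Zhu \cite{FHZ}, who bound $\sum_aE_\times(A+a)$ by index proximity: consecutive points on a rich line have close indices, and regrouping their coordinates leads to a count over a much smaller set. Related uses of order appear in \cite{SZ24,KPR}. Here the rich lines are replaced by the sets
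\[
\{(x,x'):|x-y|=|x'-y'|\},
\]
which convexity turns into monotone chains. Three consecutive points of a rich chain regroup into two triangles, each with close indices, and there are few such pairs of triangles. Hence a typical pair of triangles is shared by many $(y,y')$. This forces either a rich isometry or a pair of rich conics, and both are rare unless $P$ has many concyclic points.

Section~\ref{sEF} deduces Theorem~\ref{tEF} from two energy estimates, which are proved in Section~\ref{sprox}. Section~\ref{sD} contains the proof of Theorem~\ref{tD}, and Section~\ref{sex} collects examples.

\medskip

\noindent{\bf Notations.} We write $U\les V$ or $U=O(V)$ when $|U|$ is at most an absolute constant times $V$, and $o(\cdot)$ refers to $N\to\infty$. The letter $P$ always denotes a set of $N$ points in convex position, and $w=w(P)$. No three points of $P$ are collinear. A circle has positive radius.

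\section{The extremal polygon via energy}\label{sEF}

We prove Theorem~\ref{tEF} here, assuming Theorem~\ref{tE} and Proposition~\ref{ptype} below. For $G\subset P\times P$, define
\[
\|G\|^2:=\sum_{d>0}\#\{(x,y)\in G:|x-y|=d\}^2.
\]
Then $\|P\times P\|^2=4E(P)$. The quantity $\|G\|$ increases with $G$, and $\|G\cup G'\|\le\|G\|+\|G'\|$. The following bound is the argument of \cite{LT95}.

\begin{lm}\label{lLT}
For $B\subset P$, we have $\|B\times P\|^2\le3|B|N^2$.
\end{lm}

\begin{proof}
By Cauchy--Schwarz, $\|B\times P\|^2$ is at most $|B|$ times the number of $(x,y,z)\in P^3$ with $|x-y|=|x-z|$. There are $N^2$ such triples with $y=z$. For $y\ne z$, the bisector contains at most two points $x$.
\end{proof}

If $C$ is a circle with center $c$ and radius $r$, and $y$ is a point, the \emph{type} of $(C,y)$ is the unordered pair $\{r,|y-c|\}$. Knowing the type is equivalent to knowing both $r|y-c|$ and $r^2+|y-c|^2$. Different types rarely produce the same distance.

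\begin{prop}\label{ptype}
Let $C,C'$ be circles. There are $O(N^{26/9})$ quadruples $(x,y,x',y')\in P^4$ such that $x\in C$, $x'\in C'$, $|x-y|=|x'-y'|$, and the types of $(C,y)$ and $(C',y')$ differ.
\end{prop}

We also need a version for fixed $y,y'$, which follows from the method of Elekes, Nathanson and Ruzsa \cite{ENR}.

\begin{lm}\label{lENR}
Let $C,C'$ be circles centered at $0$, and let $y,y'\ne0$ be such that $(C,y)$ and $(C',y')$ have different types. Suppose that each of $S\subset C$ and $S'\subset C'$ has at least $\sigma\ge2$ points and determines at most $M$ distances. Then
\[
\#\{(x,x')\in S\times S':|x-y|=|x'-y'|\}\les M^{4/3}\sigma^{-2/3}+M^2\sigma^{-2}.
\]
\end{lm}

\begin{proof}
Let $A,A'\subset[-\pi,\pi)$ be the arguments of $S,S'$, measured from $y,y'$ respectively. Then $|A-A|,|A'-A'|\le4M+1$. By the law of cosines, we are counting points of $A\times A'$ on a curve
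\[
\cos\beta=\lambda\cos\alpha+\mu,\qquad\lambda>0,\quad(\lambda,\mu)\ne(1,0).
\]
Along it, $(d\beta/d\alpha)^2=\lambda^2(1-u^2)/(1-(\lambda u+\mu)^2)$ is a nonconstant rational function of $u=\cos\alpha$. So in $[-\pi,\pi)^2$ the curve consists of $O(1)$ points and $O(1)$ strictly convex or concave graphs.

Suppose that one such graph $\gamma$ contains $\nu$ points of $A\times A'$. Each translate $\gamma-p$ with $p\in A\times A'$ contains at least $\nu$ points of $(A-A)\times(A'-A')$, and two translates meet at most once. The Szemer\'edi--Trotter theorem for such families \cite{S97} gives
\[
\nu|A||A'|\les M^{4/3}(|A||A'|)^{2/3}+M^2+|A||A'|.
\]
Since $|A||A'|\les M^2$, the lemma follows.
\end{proof}

The last ingredient is a classical observation of Freiman.

\begin{lm}\label{lF}
If $A$ is a finite subset of an abelian group and $|A-A|<\frac32|A|$, then $A-A$ is a subgroup.
\end{lm}

\begin{proof}
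For $a,b\in A$, the subsets $a-A$ and $b-A$ of $A-A$ share more than $|A|/2$ elements. So every element of $A-A$ has more than $|A|/2$ representations as a difference. Any two elements therefore have representations with the same first term, and their difference lies in $A-A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tEF}]
Suppose that $E(P)\ge E(R_N)$, so that $\|P\times P\|^2\ge(2-o(1))N^3$.

\medskip
\noindent\emph{Step 1. Almost all points are concyclic.}
Partition $P$ into $S_1,S_2,\dots$ by repeatedly removing a largest concyclic subset. Put $s_i=|S_i|$, with $s_i=0$ once $P$ is exhausted; thus $s_1=w$. Fix $0<\eta<1$, and let $j\ge0$ be least with $(j+1)s_{j+1}\le\eta N$. As the harmonic series diverges, $j$ is bounded in terms of $\eta$. For $i\le j$, the sets $S_i$ lie on distinct circles, with centers $c_i$ and radii $r_i$. The remainder $P_0$ has $w(P_0)\le s_{j+1}$, so Theorem~\ref{tE} gives
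\[
\|P_0\times P_0\|^2\les(\eta^{1/5}+o(1))N^3.
\]

If $Y\subset P$ has at most $u$ points on each circle centered at $c_i$, then Proposition~\ref{ptype} with $C=C'$ gives
\[
\|S_i\times Y\|^2\le2s_iNu+O(N^{26/9}).
\]
Indeed, equal types mean $|y-c_i|=|y'-c_i|$, and then $x,y,y'$ leave at most two choices for $x'$ unless $y=y'=c_i$. Taking $Y=P_0$ and using Cauchy--Schwarz,
\[
\sum_{i\le j}\|S_i\times P_0\|\le(2js_{j+1}N^2)^{1/2}+o(N^{3/2})\le(\sqrt{2\eta}+o(1))N^{3/2}.
\]
If $c_i\ne c_{i'}$, we may take $Y=S_{i'}$ and $u=2$, so $\|S_i\times S_{i'}\|=o(N^{3/2})$. Consequently,
\begin{equation}\label{eG}
\|P\times P\|\le\|G\|+(O(\eta^{1/10})+o(1))N^{3/2},
\end{equation}
where $G$ is the union of the sets $S_i\times S_{i'}$ with $i,i'\le j$ and $c_i=c_{i'}$.

In such a product every distance occurs at most $2\min(s_i,s_{i'})$ times, so $\|S_i\times S_{i'}\|^2\le2(s_is_{i'})^{3/2}$. For each radius $r$, define $a_r$ by
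\[
a_r^{3/2}=\sum_{i\le j:\,r_i=r}s_i^{3/2}.
\]
Then $\sum_ra_r\le N$ and $a_r\le a:=w^{1/3}N^{2/3}$. Let $G_{r,r'}$ be the union of those products in $G$ with $\{r_i,r_{i'}\}=\{r,r'\}$. The triangle inequality and Cauchy--Schwarz over the centers give $\|G_{r,r}\|^2\le2a_r^3$ and, for $r\ne r'$,
\[
\|G_{r,r'}\|^2\le8(a_ra_{r'})^{3/2}\le4a_ra_{r'}(a_r+a_{r'}).
\]
By Proposition~\ref{ptype}, the cross terms between different sets $G_{r,r'}$ contribute $o(N^3)$. Hence
\[
\|G\|^2\le\sum_r2a_r^2(2N-a_r)+o(N^3)\le2N^3-2N(N-a)^2+o(N^3).
\]
Since $\eta$ is arbitrary, \eqref{eG} forces $w=N-o(N)$.

\medskip
\noindent\emph{Step 2. An almost regular polygon.}
Put $S=S_1$, $B=P\setminus S$ and $e=|B|=o(N)$. By Lemma~\ref{lLT}, $E(S)\ge(\frac12-o(1))w^3$. Identify $S$ with its set of arguments $A\subset\bbr/2\pi\mathbb Z$, and let $\rho(\theta)=|A\cap(A+\theta)|$. For some positive $\delta=o(1)$,
\[
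\sum_\theta\rho(\theta)=w^2,\qquad\sum_\theta\rho(\theta)^2\ge2E(S)\ge(1-\delta^2)w^3.
\]
Thus the set $H_0=\{\theta:\rho(\theta)\ge(1-\delta)w\}$ satisfies $\sum_{\theta\notin H_0}\rho(\theta)\le\delta w^2$, and $|H_0|\ge(1-\delta)w$. On $H=H_0-H_0$ we have $\rho\ge(1-2\delta)w$, so $|H|\le w/(1-2\delta)$. By Lemma~\ref{lF}, $H$ is a group. Almost all pairs in $A$ differ by an element of $H$, so one coset contains almost all of $A$.

This coset is a regular polygon $Q$, on the same circle as $S$, with $|Q\,\triangle\,S|=o(N)$. In particular, the center is interior to the convex hull of $S$ and does not belong to $P$.

\medskip
\noindent\emph{Step 3. Removing the exceptional points.}
Write $m_d=f_d+g_d+h_d$, where the terms count pairs with two, one and no points in $S$. We have $f_d\le N$ and $g_d\le2e$, while $\sum h_d^2\le e^3$ by Lemma~\ref{lLT}. Therefore
\[
E(P)=E(S)+2\sum_{y\in B}\sum_{x\in S}f_{|x-y|}+O(e^2N).
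\]
If $d$ is not a distance of $Q$, then $f_d\le2|S\setminus Q|=o(N)$. Every distance of $Q$ occurs at a fixed vertex $y'$ of $Q$. For $y\in B$, Lemma~\ref{lENR} therefore shows that $|x-y|$ is a distance of $Q$ for only $O(N^{2/3})$ points $x\in Q$, and hence for only $o(N)$ points $x\in S$. Uniformly in $y$, the inner sum is $o(N^2)$. Since $E(S)\le w\binom w2$ and $w=N-e$, we obtain
\[
E(P)\le\frac{N^2(N-1)}2-\Bigl(\frac32-o(1)\Bigr)eN^2.
\]
Comparison with \eqref{reg} gives $e=0$ for large $N$.

\medskip
\noindent\emph{Step 4. Concyclic sets.}
Now $m_d\le N$ and $\sum m_d=\binom N2$. Under these constraints, strict convexity shows that $\sum m_d^2$ is at most \eqref{reg}, and that equality requires $m_d=N$ for $\lfloor(N-1)/2\rfloor$ values of $d$. Each such value gives two nontrivial rotations preserving $P$. The rotation group of $P$ thus has order at least $N-1$. This order divides $N$, so $P$ is regular.
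\end{proof}

\section{Improved energy bounds via index proximity}\label{sprox}

We now prove Proposition~\ref{ptype} and Theorem~\ref{tE}. The following elementary fact will be used twice.

\begin{lm}\label{lsets}
Let $6\sqrt N\le t\le N$. A family of subsets of $P$, each of size at least $t$ and with pairwise intersections of size at most $4$, has at most $2N/t$ members. Their sizes sum to at most $2N$.
\end{lm}

\begin{proof}
Any $j$ members have total size at most $N+2j^2$. For $j=\lfloor2N/t\rfloor+1\le\sqrt N/2$, this is less than $2N<jt$. Both claims follow.
\end{proof}

\subsection*{Step 1. Close consecutive pairs}
Let $X\subset P$ be linearly ordered. The \emph{index distance} of two of its points is the difference between their positions. We say that $y$ \emph{scans} $X$ if $X$ splits into at most three intervals on each of which $x\mapsto|x-y|$ is strictly monotone.

Fix ordered sets $X,X'\subset P$, a number $1\le k\le N$, and $h\in\{3,5\}$. A \emph{matching} is a subset of $P\times P$ on which both coordinate projections are injective. A \emph{cluster} is an ordered matching $(x_i,x_i')_{i=1}^h$ in $X\times X'$ such that all index distances among the $x_i$, and among the $x_i'$, are at most $k$. The number of clusters is
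\begin{equation}\label{eclusters}
O(N^2k^{2h-2}).
\end{equation}

Suppose that $y$ scans $X$ and $y'$ scans $X'$. The set
\[
\Gamma(y,y'):=\{(x,x')\in X\times X':|x-y|=|x'-y'|\}
\]
is a disjoint union of at most nine chains, along each of which both indices are strictly monotone. Cut every chain into groups of $h$ consecutive elements, leaving fewer than $h$ over. In each coordinate the index spans of the groups of a chain sum to at most $N$, so at most $2N/k$ of them fail to be clusters.

An \emph{incidence} is a pair $(y,y')$ together with one of the clusters obtained in this way. These clusters are disjoint, so an incidence is determined by $(y,y')$ and $(x_1,x_1')$. If $(y,y')$ ranges over a subset of $P\times P$ and produces $I$ incidences, then
\begin{equation}\label{eprox}
\sum_{(y,y')}|\Gamma(y,y')|\les\frac{N^3}k+I.
\end{equation}

\subsection*{Step 2. Linearization}
Put
\[
v(x,x'):=(1,x,x',|x|^2-|x'|^2)\in\bbr^6,
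\]
and equip $\bbr^6$ with the nondegenerate symmetric form
\[
\langle(a,u,u',b),(\tilde a,\tilde u,\tilde u',\tilde b)\rangle=a\tilde b+\tilde ab-2u\cdot\tilde u+2u'\cdot\tilde u'.
\]
Then $\langle v(x,x'),v(y,y')\rangle=|x-y|^2-|x'-y'|^2$. This is a linear form of the Elekes--Sharir correspondence \cite{ES11}. Three pairs of a matching give independent vectors, and we call their span a \emph{matching space}.

\begin{lm}\label{lspace}
For every matching space $V$ there are an invertible affine map $T_V$ and an affine function $\ell_V$ such that, with $q_V(x):=|x|^2-|T_Vx|^2-\ell_V(x)$, the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $v(x,x')\in V$ if and only if $x'=T_Vx$ and $q_V(x)=0$.
\item $v(y,y')\perp V$ if and only if $|x-y|^2-|T_Vx-y'|^2=q_V(x)$ for all $x\in\bbr^2$.
\item $q_V\equiv0$ if and only if $T_V$ is an isometry. In that case, $v(y,y')\perp V$ implies $y'=T_Vy$.
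\item The pairs $(y,y')\in P\times P$ with $v(y,y')\perp V$ form a matching.
\end{enumerate}
\end{lm}

\begin{proof}
Let $V$ be spanned by $v(x_i,x_i')$, $i=1,2,3$. Define $T_V$ and $\ell_V$ by $T_Vx_i=x_i'$ and $\ell_V(x_i)=|x_i|^2-|x_i'|^2$. The vectors of $V$ with first coordinate $1$ are
\[
(1,x,T_Vx,\ell_V(x))=v(x,T_Vx)-(0,0,0,q_V(x)),\qquad x\in\bbr^2,
\]
which gives (i) and (ii). The map $T_V$ is an isometry exactly when $q_V$ is affine. In that case $q_V\equiv0$, as it vanishes at three noncollinear points. Taking $x=y$ in (ii) completes (iii). Finally, a point is determined by its distances to three noncollinear points, which gives (iv).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ptype}]
Order $X=P\cap C$ and $X'=P\cap C'$ along their circles. There are $O(N^2)$ quadruples in which $y$ is the center of $C$ or $y'$ is the center of $C'$. In all others, $y$ scans $X$ and $y'$ scans $X'$. Apply Step 1 with $h=5$ to the pairs $(y,y')$ of different types.

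We claim that the five vectors of a cluster occurring in an incidence span a space of dimension at least $4$. Otherwise they span a matching space $V$. The polynomial $q_V$ vanishes at five points of $C$, so it is a multiple, possibly zero, of the equation of $C$. Hence $T_V$ is a similarity, of some ratio $\lambda$, and it maps $C$ to $C'$. Measure $x,y$ from the center of $C$ and $x',y'$ from the center of $C'$. The radii satisfy $r'=\lambda r$, and Lemma~\ref{lspace}(ii) becomes
\[
|x-y|^2-|\lambda Ux-y'|^2=(1-\lambda^2)(|x|^2-r^2),\qquad x\in\bbr^2,
\]
with $U$ orthogonal. The linear terms give $r|y|=r'|y'|$, and the constant terms give $r^2+|y|^2=r'^2+|y'|^2$. So the types agree, a contradiction.

For a given cluster, the vectors $v(y,y')$ therefore lie in a space of dimension at most $2$, and the pairs $(y,y')$ lie on an affine line in $\bbr^4$. Such a line contains at most two points of $P\times P$. By \eqref{eclusters} and \eqref{eprox}, the number of quadruples is $O(N^3/k+N^2k^8)$. Take $k=N^{1/9}$.
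\end{proof}

Conics other than circles support very few matching spaces.

\begin{lm}\label{lconic}
Let $\mathcal D,\mathcal D'$ be ellipses, hyperbolas or parabolas, with $\mathcal D'$ not a circle. At most four matching spaces $W$ satisfy $\{q_W=0\}=\mathcal D$ and $T_W\mathcal D=\mathcal D'$.
\end{lm}

\begin{proof}
The space $W$ is determined by $\mathcal D$ and $T_W$, and at most four isometries preserve $\mathcal D'$. So it is enough to show that $R=T_{W_2}T_{W_1}^{-1}$ is an isometry for any two such spaces. The map $R$ preserves $\mathcal D'$, and $|z|^2-|Rz|^2$ agrees on $\mathcal D'$ with an affine function. Hence
\[
\mathrm{Id}-A^{\top}A=\mu Q
\]
for some $\mu\in\bbr$, where $A$ is the linear part of $R$ and $Q$ is the matrix of the quadratic part of $\mathcal D'$.

If $\mathcal D'$ has a center, write it as $z^{\top}Qz=1$. Then $A^{\top}QA=Q$, so $Q^{-1}A^{\top}A=A^{-1}Q^{-1}A$. Multiplying the displayed equation by $Q^{-1}$ and taking traces gives $\mu=0$.

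If $\mathcal D'$ is a parabola, apply a similarity to write it as $z_2=z_1^2$. Then $Rz=(\alpha z_1+\beta,\ \alpha^2z_2+2\alpha\beta z_1+\beta^2)$. The coefficients of $z_2^2$ and $z_1z_2$ in $|z|^2-|Rz|^2$ must vanish, so $\alpha=\pm1$ and $\beta=0$.
\end{proof}

\subsection*{Step 3. Rich isometries}
We use the following theorem of Petridis, Roche-Newton, Rudnev and Warren \cite{PRRW}, in the case of the field $\bbc$.

\begin{lm}\label{lPRRW}
Let $\mathcal G$ be a finite set of maps $z\mapsto az+b$ with $a\ne0$, viewed as points $(a,b)\in\bbc^2$. Suppose that at most $m$ of them have the same $a$, and that at most $M$ lie on any complex line. Then
\[
\#\{(g_1,g_2,g_3,g_4)\in\mathcal G^4:g_1^{-1}g_2=g_3^{-1}g_4\}\les m^{1/2}|\mathcal G|^{5/2}+M|\mathcal G|^2.
\]
\end{lm}

For an isometry $g$, put $t_g=|P\cap gP|$.

\begin{lm}\label{liso}
For $6\sqrt N\le\tau\le N$,
\[
\sum_{g:\,t_g\ge\tau}t_g^2\les\frac{N^{11/3}}\tau+N^3\Bigl(\frac w\tau\Bigr)^{1/2}.
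\]
\end{lm}

\begin{proof}
Identify $\bbr^2$ with $\bbc$. Let $P'$ be $P$ or its complex conjugate, and let $\mathcal G$ be the set of orientation-preserving isometries $g$ with $|gP\cap P'|\ge\tau$. The two choices of $P'$ account for all isometries. By dyadic summation, it suffices to prove
\begin{equation}\label{erich}
|\mathcal G|\les N^{11/3}\tau^{-3}+N^3w^{1/2}\tau^{-5/2}.
\end{equation}

A nonzero vector occurs at most twice as a difference in a set in convex position. So for the maps $g\in\mathcal G$ with a given linear part, the sets $P\cap g^{-1}P'$ meet pairwise in at most two points. Lemma~\ref{lsets} allows us to take $m=2N/\tau$. Every other line has the form $\{g:g(z_0)=z_1\}$. On it, the pairs $(x,gx)$ with $x\ne z_0$ are all distinct, and for fixed $x$ the points $gx$ are concyclic. So it contains at most $Nw/(\tau-1)$ elements of $\mathcal G$, and we may take $M=2Nw/\tau$.

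By Cauchy--Schwarz,
\[
\sum_{g_1,g_2\in\mathcal G}t_{g_1^{-1}g_2}=\sum_{g_1,g_2\in\mathcal G}|g_1P\cap g_2P|\ge\frac{|\mathcal G|^2\tau^2}N,
\]
and the terms equal to $1$ contribute at most half of the right-hand side. A segment is mapped to a congruent ordered segment by exactly two isometries, so $\sum_{t_g\ge2}t_g^2\les N^3$ by Lemma~\ref{lLT}. Cauchy--Schwarz and Lemma~\ref{lPRRW} now give
\[
\frac{|\mathcal G|^4\tau^4}{N^2}\les N^3\Bigl(\Bigl(\frac N\tau\Bigr)^{1/2}|\mathcal G|^{5/2}+\frac{Nw}\tau|\mathcal G|^2\Bigr),
\]
which implies \eqref{erich}.
\end{proof}

\subsection*{Step 4. The energy of a scanned set}

\begin{lm}\label{lrect}
Let $X,Y\subset P$ be disjoint, and suppose that every $y\in Y$ scans $X$. Then $\|X\times Y\|^2\les N^{14/5}(w+\sqrt N)^{1/5}$.
\end{lm}

\begin{proof}
Put $t=w+6\sqrt N$. By Lemma~\ref{lLT}, we may assume $t\le N$. Set
\[
k=(N/t)^{1/5}\le N^{1/10},\qquad\tau=N/k^2\ge t.
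\]
Apply Step 1 with $X'=X$, $h=3$ and $(y,y')\in Y\times Y$. By \eqref{eprox}, it suffices to show that there are $O(N^3/k)$ incidences. For an incidence, let $V$ be the matching space of its cluster, so that $v(y,y')\perp V$. Let $\beta$ be the number of pairs in $P\times P$ whose vectors are orthogonal to $V$. There are four cases.

\smallskip
\emph{Case 1: $T_V$ is an isometry $g$ with $t_g\ge\tau$.} Here $y'=gy$ and $x_1'=gx_1$, so the incidence is determined by $(g,x_1,y)$. By Lemma~\ref{liso}, the count is $O(N^{8/3}k^2+N^3k^{-3/2})=O(N^3/k)$.

\smallskip
\emph{Case 2: $T_V$ is an isometry $g$ with $t_g<\tau$.} The set $X_k$ of pairs in $X\times X$ at index distance at most $k$ is covered by $O(N/k)$ sets $B\times B$ with $|B|\les k$. Lemma~\ref{lLT}, applied to each $B$, gives
\[
\|X_k\|^2\les(N/k)^2k^3=N^2k.
\]
This bounds the number of choices for $(x_1,x_2,x_1',x_2')$. There remain two choices for $g$ and fewer than $\tau$ for $y$. The count is $O(N^2k\tau)=O(N^3/k)$.

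\smallskip
\emph{Case 3: $T_V$ is not an isometry and $\beta\le t$.} By \eqref{eclusters}, the count is $O(N^2k^4t)=O(N^3/k)$.

\smallskip
\emph{Case 4: $T_V$ is not an isometry and $\beta>t$.} By Lemma~\ref{lspace}(iv), the three-dimensional space $W=V^\perp$ is a matching space. If $T_W$ were an isometry, Lemma~\ref{lspace}(iii) would give $x_i'=T_Wx_i$ and hence $T_V=T_W$. So $q_W\not\equiv0$. The sets $\mathcal D=\{q_W=0\}$ and $\mathcal D'=T_W\mathcal D$ each contain more than $t$ points of $P$. Thus they are nondegenerate conics and are not circles.

Distinct nondegenerate conics share at most four points. Since $y\in\mathcal D$, Lemma~\ref{lsets} leaves at most $2N$ choices for $(\mathcal D,y)$ and $2N/t$ for $\mathcal D'$. Lemma~\ref{lconic} then leaves four choices for $W$, and there are at most $N$ for $x_1$. These determine $y'=T_Wy$ and $x_1'=T_Vx_1$. The count is $O(N^3/t)=O(N^3/k)$.
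\end{proof}

\subsection*{Step 5. Covering all pairs}
The distance from a vertex may oscillate many times along a convex polygon. We show that two arcs can seldom both oscillate with respect to each other.

Split $P$ into nonempty arcs $X_1,\dots,X_L$ of consecutive vertices, all ordered counterclockwise. Call $(X_i,X_j)$ \emph{good} if $i\ne j$ and either every point of $X_i$ scans $X_j$, or every point of $X_j$ scans $X_i$.

\begin{lm}\label{larcs}
All but $O(L)$ pairs of arcs are good.
\end{lm}

\begin{proof}
Let $I_j$ be the set of $y\in P\setminus X_j$ for which $x\mapsto|x-y|$ is not strictly monotone on $X_j$. List $P\setminus X_j$ counterclockwise, starting after $X_j$. A half-plane meets $P$ in an arc. So for consecutive vertices $x,x^+$ of $X_j$, the condition $|y-x^+|\le|y-x|$ defines an initial segment of this list, and $|y-x^+|\ge|y-x|$ defines a final segment. Thus $I_j$ is the intersection of the longest such initial segment with the longest such final segment. In particular, it is an arc.

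When $I_j\ne\emptyset$, let $a_j$ be the first endpoint of an edge giving the longest initial segment, and let $b_j$ be the second endpoint of an edge giving the longest final segment. For $y\in I_j$, the segment $a_jy$ makes an acute angle with the edge leaving $a_j$, and $b_jy$ makes an acute angle with the edge entering $b_j$. By convexity,
\begin{equation}\label{eacute}
\begin{aligned}
\angle ya_jz&<\pi/2&&\text{for every vertex $z$ after $a_j$ and before $y$},\\
\angle yb_jz&<\pi/2&&\text{for every vertex $z$ after $y$ and before $b_j$}.
\end{aligned}
\end{equation}

Call $\{i,j\}$ \emph{mutual} if $X_i\subset I_j$ and $X_j\subset I_i$. Suppose that $\{i,j\}$ and $\{i',j'\}$ are mutual, where $i,j,i',j'$ are distinct and in counterclockwise order. By \eqref{eacute}, the convex quadrilateral $b_ia_jb_{i'}a_{j'}$ has four acute angles, which is impossible. Two distinct pairs with the same sum modulo $L$ can be labeled in this way, since they correspond to parallel chords of a regular $L$-gon. So there are at most $L$ mutual pairs.

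Finally, for each $j$, at most two arcs meet $I_j$ without being contained in it. Apart from the pairs arising in this way and those with $i=j$, every pair that is not good is mutual.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tE}]
Start with the single arc $P$ and repeatedly halve all arcs, as evenly as possible, until only single points remain. At level $j$ there are at most $2^j$ arcs, each of size $O(N/2^j)$. For distinct $x,y\in P$, consider the first level at which their arcs form a good pair. Such a level exists, and the parent arcs do not form a good pair. By Lemma~\ref{larcs}, only $O(2^j)$ pairs of arcs are selected at level $j$. Applying Lemma~\ref{lrect} to the union of each selected pair gives
\[
\|P\times P\|\les\sum_{j\ge1}2^j\Bigl(\frac N{2^j}\Bigr)^{7/5}(w+\sqrt N)^{1/10}\les N^{7/5}(w+\sqrt N)^{1/10}.
\]
Squaring proves the energy bound. The bound on $D(P)$ follows from $D(P)E(P)\ge\binom N2^2$.
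\end{proof}

\section{Distinct-distance estimates}\label{sD}

\begin{proof}[Proof of Theorem~\ref{tD}]
Put $K=N^{1/100}$ and assume $D(P)\le KN$. Then $E(P)\ges N^3/K$, so by Theorem~\ref{tE} some circle contains $\ges N/K^5$ points of $P$. Take its center as the origin. Let $S_1,\dots,S_J$ be the nonempty intersections of $P$ with circles centered at $0$, with sizes $s_1\ge\dots\ge s_J$. Then $J\ge J(P)$, $s_1\ges N/K^5$ and $\sum s_i\ge N-1$.

Choose $y_j\in S_j$, and let $\Delta_{ij}$ be the set of positive distances from $y_j$ to $S_i$. Thus $|\Delta_{ij}|\ge(s_i-1)/2$. Call $(i,j)$ \emph{admissible} if $i\le j$ and $s_i\ge N/K^7$. Distinct admissible pairs have different types, so Lemma~\ref{lENR} gives
\begin{equation}\label{eoverlap}
|\Delta_{ij}\cap\Delta_{i'j'}|\les K^6N^{2/3}.
\end{equation}

Let $J_0=\lceil5KN/s_1\rceil\les K^6$. If $J\ge J_0$, then by \eqref{eoverlap} the sets $\Delta_{1j}$ with $j\le J_0$ contain together at least $2KN-O(K^{18}N^{2/3})>KN$ distances. Hence $J\les K^6$, and the sets $S_i$ with $s_i<N/K^7$ contain $o(N)$ points in total. Using all admissible pairs, we get
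\[
D(P)\ge\frac12\sum_{i=1}^J(J-i+1)s_i-o(JN)-O(K^{30}N^{2/3}).
\]
The last term is $o(N)$. As the $s_i$ are nonincreasing, the sum is at least $(J+1)(N-1)/2$. This proves (i).

If $D(P)\le(\frac34-\ep)N$, then (i) gives $J(P)=1$. If the center belonged to $P$, the other points would lie in an open half-circle, and an extreme one would determine $N-2$ distances to the rest. So $P$ is concyclic. Its set of arguments $A\subset\bbr/2\pi\mathbb Z$ satisfies $|A-A|\le2D(P)+1<\frac32N$. By Lemma~\ref{lF}, $A$ lies in a coset of a finite subgroup, which proves (ii).
\end{proof}

We also obtain the convex case of the problem of Erd\H{o}s and Davies considered in \cite{PS26}.

\begin{cor}
If $P$ is in convex position and spans no isosceles triangle, then $D(P)/N\to\infty$ as $N\to\infty$.
\end{cor}

\begin{proof}
Suppose that $D(P)\le KN$ with $K$ fixed. Theorem~\ref{tE} gives $\ges N/K^5$ concyclic points. Their arguments form a set $A\subset[0,2\pi)$ with $|A-A|\le4KN+1$ and with no three-term arithmetic progression. Ruzsa \cite{R92} proved that $|A-A|/|A|\to\infty$ as $|A|\to\infty$ for progression-free sets of integers, and the same follows for reals by a Freiman isomorphism. So $N$ is bounded in terms of $K$.
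\end{proof}

\section{Examples}\label{sex}

\subsection{The hypotheses of Theorem~\ref{tEF}}
The rhombus formed by two equilateral triangles has energy $26$, while the square has energy $20$. So Conjecture~\ref{conj} does not extend to $N=4$.

Convexity is also needed. Let $6\mid n$ and add the center to $R_n$. The multiplicity of the radius rises from $n$ to $2n$, so the energy becomes
\[
\frac{n^3}2+\frac{9n^2}4>\frac{n(n+1)^2}2=E(R_{n+1}).
\]

\subsection{Unions of regular polygons}
Inscribe two regular $m$-gons in one circle, with an angular offset that is an irrational multiple of $\pi$. Their union has $N=2m$ points, lies in no regular polygon, and determines at most $m/2+m=3N/4$ distances. Hence the constant in Theorem~\ref{tD}(ii) cannot be increased.

Next let $N=Jm$ with $m>2J$. Split $R_N$ into $J$ regular $m$-gons and dilate them about the center by distinct factors close to $1$. The resulting set $P$ is in convex position, $J(P)=J$, and
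\[
D(P)\le\frac{Jm}2+\binom J2m=\frac{JN}2.
\]
Thus the first term in Theorem~\ref{tD}(i) is sharp up to a factor of two. We do not expect the exponents $29/10$ and $101/100$ to be optimal.

\end{document}
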